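# The sharp error threshold for Almgren's regularity theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goering and Skorobogatova constructed almost-minimizing $m$-currents with error $r^{m+2\alpha}$, $\alpha<1$, whose singular sets have positive measure. They left open the case $\alpha=1$. We determine the exact threshold. With error $\varepsilon r^{m+2}$, every closed nowhere dense subset of an $m$-plane is a singular set. With error $o(r^{m+2})$, the singular set has Hausdorff dimension at most $m-2$, in every codimension and for every multiplicity.

## 1. Results

Let $m\ge2$ and $n\ge1$. A *cycle* in an open set $\mathcal U\subset\mathbb R^{m+n}$ is an integer rectifiable $m$-current $T$ of locally finite mass with $\partial T=0$ in $\mathcal U$. For a current with boundary, remove $\operatorname{spt}\partial T$ from $\mathcal U$. We say that $T$ has *gauge* $\omega$ if, for some $R_0\in(0,\infty]$,
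$$\|T\|(\mathbf B_r(x))\le\|T+\partial S\|(\mathbf B_r(x))+\omega(r)r^m\tag{1}$$
whenever $r\le R_0$, $\mathbf B_r(x)\Subset\mathcal U$, and $S$ is an integral current compactly supported in $\mathbf B_r(x)$. The $(C_0,2\alpha,R_0)$-almost minimizers of [GS] correspond to $\omega(r)=C_0r^{2\alpha}$. A point of $\operatorname{spt}T$ is *regular* if the support is an embedded $C^{1,\beta}$ submanifold near it, for some $\beta>0$. The remaining points form $\operatorname{Sing}T$.

**Previous results.** Almgren [Al] proved $\dim_{\mathcal H}\operatorname{Sing}T\le m-2$ for minimizers; see also De Lellis–Spadaro [DS3]. Spolaor [Sp] extended this to semicalibrated currents. For general almost minimizers, Bombieri [Bo] proved that the regular set is dense, and Resende [Re] studied Lipschitz approximation. For boundaries of sets, Tamanini [Ta] proved the bound $m-7$.

For each $\alpha<1$, Goering and Skorobogatova [GS] constructed almost minimizers whose singular set *contains* a given closed nowhere dense subset of a plane. They also gave branched examples for $m=n=2$.

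For stationary varifolds, Hirsch–Spolaor [HS] bound the singular set of two-valued Lipschitz graphs. Krummel–Minter–Wickramasekera [KMW] bound the branch set, assuming an $\varepsilon$-regularity theorem that represents the varifold as a Lipschitz multigraph. Neither hypothesis is available for almost minimizers.

**Theorem A.**

1. *If a cycle $T$ has gauge $\omega(r)=o(r^2)$, then $\dim_{\mathcal H}\operatorname{Sing}T\le m-2$. If $n=1$, the bound is $m-7$.*
2. *Let $\varepsilon>0$, $Q\ge2$, and let $K\subset\mathbb R^m\times\{0\}$ be closed and nowhere dense in that plane. There is a sum $T$ of $Q$ entire $C^\infty$ graphs with gauge $\varepsilon r^2$, $R_0=\infty$, and $\operatorname{Sing}T=K$.*
3. *If $n\ge2$, there is also a Lipschitz $Q$-valued graph with gauge $\varepsilon r^2$, $R_0=\infty$, and singular set $K\cup\Sigma$. Here $\Sigma$ is a smooth $(m-2)$-manifold of genuine branch points of order $Q$, and $K\subset\overline\Sigma$.*

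*In parts 2 and 3, the tangent cone at each singular point is the plane $\mathbb R^m$ with multiplicity $Q$.*

Parts 2 and 3 answer the question of [GS] and strengthen both of its main theorems. Part 1 shows that the exponent cannot be improved further. Thus Almgren's bound holds for all $(C_0,2\alpha,R_0)$-almost minimizers, $C_0>0$, **if and only if $\alpha>1$**. The dimensions in part 1 are optimal already for minimizers.

Part 1 follows from a more general result.

**Theorem B.** *Let $T$ be a cycle with gauge $C_0r^{2\alpha}$ for some $\alpha>0$. If its varifold is stationary, then $\dim_{\mathcal H}\operatorname{Sing}T\le m-2$.*

Neither hypothesis can be dropped: stationarity alone allows two planes crossing in dimension $m-1$. Moreover, the currents in Theorem A(1) need not be locally minimizing, and their blow-ups need not be Dir-minimizing (Section 8).

**Sources of ideas.** Frequency functions and center manifolds are due to Almgren. Comparison with minimal graphs in place of planes comes from Brena–De Lellis–Franceschini [BDF]. Gehring-type estimates for the excess appear in [DS3, HS], and measure-valued blow-ups in [HS]. Sorting points by decay rate before constructing a center manifold follows Krummel–Wickramasekera; see [KMW]. The polynomial frequency weights follow Kukavica. I also recall the gluing of minimal graphs from announced work on stationary varifolds that I am unable to cite; no result of that work is used.

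## 2. Standard tools

Write $X=(y,v)\in\mathbb R^m\times\mathbb R^n$ and $\mu=\|T\|$. Balls in $\mathbb R^m$ are denoted $B_r$, and $\mathbf C_r=B_r\times\mathbb R^n$. The current $T_{x,r}$ is the image of $T$ under $X\mapsto(X-x)/r$. Ambient integrals are taken with respect to $\mu$. The following facts are in [Si].

**(F1)** Stationary integral varifolds satisfy the monotonicity formula, with $\mu(\mathbf B_s(X))\ge cs^m$ on the support. Under mass bounds they are compact, supports converge, and density is upper semicontinuous. In a stationary cone, the points with density at least that of the vertex form a subspace, the *spine*. Outside a set of dimension at most $m-2$, every point has a tangent cone whose spine has dimension at least $m-1$.

**(F2)** Cycles in a ball with locally bounded masses, satisfying (1) in all sub-balls with errors tending to zero, subconverge to a minimizing cycle. The mass measures also converge. This is the cut-and-paste argument of [Si, 34.5], with an additive error $o(1)$. A minimizing cone that is not a multiple of a plane has spine of dimension at most $m-2$.

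**(F3)** For any set $F$, one has $\limsup_{r\to0}r^{-d}\mathcal H^d_\infty(F\cap\mathbf B_r(x))>0$ at $\mathcal H^d$-a.e. $x\in F$. The content $\mathcal H^d_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets.

We need three facts about $Q$-valued maps.

**(Q1)** There is a Lipschitz map $\xi:\mathcal A_Q(\mathbb R^n)\to\mathbb R^L$ with a Lipschitz left inverse $\varrho$ defined on $\mathbb R^L$, such that $|D(\xi\circ u)|=|Du|$. Lipschitz maps are dense in $W^{1,2}$ for the distance $\|\xi\circ u-\xi\circ u'\|_{W^{1,2}}$ [DS1, Chapter 2]. The graph $\mathbf G_f$ of a Lipschitz map on $B_s$ has boundary determined by $f|_{\partial B_s}$. For small $\operatorname{Lip}f$, its mass is $Q|B_s|+\frac12(1+O(\operatorname{Lip}(f)^2))\int|Df|^2$ [DS2].

**(Q2)** A Dir-minimizer on a ball is continuous. The set where all its $Q$ values coincide is either the whole ball or has dimension at most $m-2$ [DS1, Theorem 0.9 and Proposition 3.22].

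**(Q3)** Let $T$ have bounded support, no boundary in $\mathbf C_4$, projection $Q[\![B_4]\!]$, and $\mu(\mathbf C_4)-Q|B_4|\le E$. For $CE<\lambda<1$, there are $f:B_3\to\mathcal A_Q$ and $\mathcal K\subset B_3$ such that
$$\operatorname{Lip}f\le C\lambda^{1/2},\qquad T=\mathbf G_f\text{ over }\mathcal K,\qquad |B_3\setminus\mathcal K|\le CE/\lambda.$$
No minimality is required [DS3, Part I, Proposition "Lipschitz approximation"].

A *solution* will mean a classical solution of the minimal surface system. Interior elliptic estimates and the inverse function theorem in $C^{2,1/2}$ give the following.

**(E1)** Solutions with bounded first and second derivatives satisfy $\|\psi_1-\psi_2\|_{C^k(B')}\le C\|\psi_1-\psi_2\|_{L^1(B)}$ for $B'\Subset B$.

**(E2)** If $\|\psi\|_{C^3(B)}$ is small and its graph has mean curvature $\mathbf H$, there is a solution within $C\|\mathbf H\|_{C^1}$ of $\psi$ in $C^2(B)$.

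## 3. Two consequences of almost minimality

Call $T$ *$\delta$-admissible in $\mathbf B_R$* if it is a stationary cycle there, $0\in\operatorname{spt}T$, and all balls $\mathbf B_s(X)\Subset\mathbf B_R$ satisfy both $\mu(\mathbf B_s(X))\le\Theta s^m$ and (1) with $\omega\equiv\delta$. Constants may depend on $m,n,\Theta$ and on fixed radii. The exponent $\gamma\in(0,1]$ may be decreased finitely many times.

We first derive a comparison inequality. Let $T$ be $\delta$-admissible in $\mathbf B_6$. Put $t=|\vec T-e_1\wedge\dots\wedge e_m|$ and suppose $\int_{\mathbf B_6}t^2\le E$. Here $o(\cdot)$ refers to $E\to0$.

As $E\to0$, every varifold limit is a union of horizontal discs, finitely many of which meet $\mathbf B_5$. So, for small $E$, there is $\tau\in(1,2)$ such that the support misses $\overline B_4\times\{|v|=\tau\}$. The restriction $T'$ to $B_4\times\{|v|<\tau\}$ projects to $Q[\![B_4]\!]$, and
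$$\|T'\|(\mathbf C_s)-Q|B_s|=\tfrac12\int_{\mathbf C_s}t^2\,d\|T'\|.$$
In particular $1\le Q\le C$. Apply (Q3) with $\lambda=E^{1/(2m)}$. Then
$$\int_{B_3}|Df|^2\le CE,\qquad\|T'-\mathbf G_f\|(\mathbf C_3)\le CE^{1-1/(2m)}.$$

For all $s\in(2,3)$ outside a set of measure $o(1)$, the slice of $T'-\mathbf G_f$ at $|y|=s$ has mass at most $E^{1-3/(4m)}$. Call these radii *usable*. By the isoperimetric inequality, such a slice has a filling in $\mathbf B_5$ of mass at most $CE^{(4m-3)/(4m-4)}=o(E)$.

Let $g=f$ on $\partial B_s$, with $\operatorname{Lip}g=o(1)$. Replace $T'$ in $\mathbf C_s$ by $\mathbf G_g$ plus this filling. Then (1) gives
$$\int_{\mathbf C_s}t^2\,d\|T'\|\le(1+o(1))\int_{B_s}|Dg|^2+o(E)+C\delta.\tag{2}$$

**Lemma 1.** *Let $T$ be $\delta$-admissible in $\mathbf B_2$, with $\delta\le1$. Let $\vec P$ be a continuous field of oriented planes with oscillation at most $\delta$, and put $t=|\vec T-\vec P|$. If $\int_{\mathbf B_2}t^2\le\delta$, then*
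$$\int_{\mathbf B_1}t^4\le C\delta^\gamma\int_{\mathbf B_2}t^2.$$

*Proof.* Put $\sigma=m/(m+1)$. In the setting of (2), with $E=\int_{\mathbf B_6}t^2$, we claim that for every $\eta\in(0,1)$,
$$\int_{\mathbf B_1}t^2\le C\eta E+C_\eta\Big(\int_{\mathbf B_6}t^{2\sigma}\Big)^{1/\sigma}+C\delta.\tag{3}$$
If $E$ is bounded below in terms of $\eta$, this follows from $t\le2$.

Otherwise choose a usable $s$ with $\int_{B_s\setminus B_{s-\eta}}|Df|^2\le C\eta E$. Let $\chi$ vanish on $B_{s-\eta}$ and increase linearly to $1$ on $\partial B_s$. Set $g=\varrho(\chi\,\xi\circ f+(1-\chi)c)$, where $c$ is the mean of $\xi\circ f$. The Sobolev–Poincaré inequality gives
$$\int_{B_s}|Dg|^2\le C\eta E+C\eta^{-2}\Big(\int_{B_3}|Df|^{2\sigma}\Big)^{1/\sigma}.$$
The last integral is at most $C\int t^{2\sigma}$ over $\mathcal K$. Over $B_3\setminus\mathcal K$ it is $o(E^\sigma)$, by Hölder's inequality. So (2) proves (3).

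Now let $t$ be as in the lemma and put $\phi=t^2$. Write $[\cdot]_s$ for the $\mu$-average on $\mathbf B_s(X)$, where $X\in\operatorname{spt}T$. Freezing $\vec P$ at $X$ and fixing $\eta$ small, we obtain
$$[\phi]_s\le\tfrac12[\phi]_{6s}+C[\phi^\sigma]_{6s}^{1/\sigma}+C\delta.$$

Let $1\le a<b\le2$ and $\lambda\ge\lambda_0:=C_1\delta(b-a)^{-m}$, with $C_1$ large. At almost every $X\in\mathbf B_a$ with $\phi(X)>\lambda$, there is a stopping radius $s<(b-a)/30$ with $[\phi]_s\ge\lambda$ and $[\phi]_{6s},[\phi]_{30s}\le\lambda$. For this radius,
$$\mu(\mathbf B_{6s}(X))\le C\lambda^{-\sigma}\int_{\mathbf B_{6s}(X)\cap\{\phi>c\lambda\}}\phi^\sigma.$$
Vitali's lemma yields
$$\int_{\mathbf B_a\cap\{\phi>\lambda\}}\phi\le C\lambda^{1-\sigma}\int_{\mathbf B_b\cap\{\phi>c\lambda\}}\phi^\sigma.$$
Multiply by $\gamma\lambda^{\gamma-1}$ and integrate over $\lambda\ge\lambda_0$:
$$\int_{\mathbf B_a}\phi^{1+\gamma}\le\lambda_0^\gamma\int_{\mathbf B_2}\phi+C\gamma\int_{\mathbf B_b}\phi^{1+\gamma}.$$
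For small $\gamma$, iteration along the radii $2-2^{-k}$ absorbs the last term. Finally, $\phi^2\le4\phi^{1+\gamma}$. ∎

**Lemma 2.** *Let $T_k$ be $\delta_k$-admissible in $\mathbf B_6$, with $h_k\to0$ and $\delta_k=o(h_k^2)$. Suppose $|v|\le Ch_k$ on the support and $\int|\vec T_k-e_1\wedge\dots\wedge e_m|^2\le Ch_k^2$. Along a subsequence, there is a Dir-minimizer $u$ on $B_1$ such that*
$$\int\phi(y,v/h_k)\,d\|T_k\|\to\int\sum_i\phi(y,u_i(y))\,dy\qquad\text{for all }\phi\in C_c(\mathbf C_1).$$

*Proof.* Use the construction above with $E=Ch_k^2$. The maps $u_k=f_k/h_k$ are bounded in $W^{1,2}(B_3)$ and subconverge in $L^2$ to some $u$. This gives the stated convergence.

Since $|B_3\setminus\mathcal K_k|\to0$, we have $1_{\mathcal K_k}D(\xi\circ u_k)\rightharpoonup D(\xi\circ u)$. Hence, whenever $s_k\to s$,
$$\int_{B_s}|Du|^2\le\liminf h_k^{-2}\int_{\mathbf C_{s_k}}t^2\,d\|T_k\|.$$

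Let $u'\in W^{1,2}$ equal $u$ outside $B_1$, and choose a Lipschitz $u''$ within $\eta^2$ of $u'$ in $W^{1,2}$. Choose usable radii $s_k\to s$ such that $u_k$ and $u''$ have energy at most $C\eta$ in $B_{s_k}\setminus B_{s_k-\eta}$. With $\chi$ as before, insert
$$g=h_k\,\varrho\big(\chi\,\xi\circ u_k+(1-\chi)\,\xi\circ u''\big)$$
in (2). In the limit, $\int_{B_s}|Du|^2\le\int_{B_s}|Du'|^2+C\eta$. Let $\eta\to0$. ∎

## 4. Curved reference surfaces

### 4.1 First variation identities

Let $M$ be an oriented $C^5$ graph with second fundamental form $A$, mean curvature $\mathbf H=\operatorname{tr}A$, and $|A|+|\nabla A|\le\kappa$. Let $p$ be the nearest-point projection and $z=X-p(X)$. Suppose that, in the region considered, the stationary cycle $T$ lies in a thin tubular neighborhood of $M$, and $p_\#T=Q[\![M]\!]$. Constants here depend on an upper bound for $\kappa$. Objects on $M$ are evaluated at $p(X)$.

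Let $P$ and $\Pi$ be the orthogonal projections onto the tangent planes of $M$ and $T$. Define
$$t=|\vec T-\vec P|,\qquad W=P(\mathrm{Id}-\Pi)P,\qquad U=P^\perp\Pi P,$$
$$e=|z|\big(|\mathbf H|+|\nabla\mathbf H|+\kappa|z|+t^2\big).$$
Then $U^{\mathsf T}U=W-W^2\le W$. Principal angles give $|\operatorname{tr}W-t^2|\le Ct^4$.

For compactly supported $C^1$ functions $f$ and tangent fields $Z$ on $M$, we claim:
$$\Big|\int f\operatorname{tr}W+z\cdot U\nabla f\Big|\le C\int(|f|+|\nabla f|)e,\tag{4}$$
$$\Big|\int|z|^2\operatorname{div}Z+2z\cdot UZ\Big|\le C\int(|Z|+|z||\nabla Z|)e,\tag{5}$$
$$\Big|\int\tfrac12t^2\operatorname{div}Z-W:\nabla Z\Big|\le C\int\big((|Z|+|\nabla Z|)e+\kappa|Z||z|t\big).\tag{6}$$

Let $A_z$ be the shape operator and $\Gamma=(\mathrm{Id}-A_z)^{-1}$. Then $Dp=\Gamma P$, so
$$\operatorname{div}_Tz=\operatorname{tr}W-\operatorname{tr}((\mathrm{Id}-W)A_z\Gamma)
=\operatorname{tr}W-\mathbf H\cdot z+O(\kappa|z|^2+\kappa|z|\operatorname{tr}W).\tag{7}$$
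Testing stationarity with $fz$ gives (4). Testing with $|z|^2Z$, and using $\nabla|z|^2=2z$, gives (5).

For (6), test with $\Gamma^{-1}Z$. Its derivative in the direction $V$, with $\eta=\Gamma PV$, is
$$\Gamma^{-1}\nabla_\eta Z-(\nabla_\eta A)_zZ-A_{P^\perp V}Z+A(\eta,\Gamma^{-1}Z).$$
Take the trace against $\Pi$.

- The first term gives $\operatorname{div}Z-W:\nabla Z+O(\kappa|z|t^2|\nabla Z|)$.
- By the Codazzi equation, the second gives $-z\cdot\nabla_Z\mathbf H+O(\kappa|z|(|z|+t^2)|Z|)$.
- The last two cancel up to $O(\kappa|z|t|Z|)$.

The oriented Jacobian of $p$ on $T$ is $(1-t^2/2)\det\Gamma=1-t^2/2+O(e)$. Its product with $\operatorname{div}Z$ integrates to $Q\int_M\operatorname{div}Z=0$. Subtracting this identity proves (6).

Fix $o\in M$, and let $\rho$ be the geodesic distance from $o$. For $r\le1$ below the injectivity radius, put $Y=\rho\nabla\rho$ and $q=(r^2-\rho^2)_+$. Define
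$$H=\int q^2|z|^2,\quad\mathcal D=\tfrac16\int q^3t^2,\quad I=\int q^2z\cdot UY,\quad G=\int q^2W(Y,Y),$$
$$N=\mathcal D/H,\qquad\mathcal E=\int\big((rq^2+r^2q|z|)e+q^3t^4\big).$$
We write $H_o$ and $N_o$ when the center matters. Note that $I^2\le HG$ and $rH'=4r^2\int q|z|^2$.

Use $f=q^3$ in (4), $Z=q^2Y$ in (5), and $Z=q^3Y$ in (6). Since $\nabla Y=\mathrm{Id}+O(\kappa\rho^2)$, we get
$$\mathcal D=I+e_1,\qquad rH'=(m+4)H+2I+e_2,\qquad r\mathcal D'=(m+4)\mathcal D+2G+e_3,$$
where $|e_1|+|e_2|\le C\mathcal E$ and $|e_3|\le C\mathcal E+C\kappa r\mathcal D$. Also $GH-I\mathcal D\ge I(I-\mathcal D)\ge-\mathcal D|e_1|$. Therefore, wherever $H>0$,
$$r(\log(1+N))'\ge-C\frac{\mathcal E}H-C\kappa r,\qquad
\Big|\frac{rH'}H-(m+4)-2N\Big|\le C\frac{\mathcal E}H.\tag{8}$$

### 4.2 Local estimates

For $0<h\le\delta$, call $(T,M)$ a *$(\delta,h)$-pair in $\mathbf B_R$* if $T$ is $\delta$-admissible there and $M$ is the graph of $\psi:B_R\to\mathbb R^n$, with
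$$\|\psi\|_{C^5}\le\delta,\qquad|\mathbf H|+|\nabla\mathbf H|\le\delta h,\qquad|v-\psi(y)|\le h\text{ on }\operatorname{spt}T.$$
We always take $\delta$ small. Estimates for pairs are made in any fixed smaller ball.

By (F2) and the constancy theorem, $T$ is close to a plane of multiplicity $Q\ge1$, suitably oriented. Thus both $p$ and the vertical projection have degree $Q$, and $\int t^2\to0$ as $\delta\to0$. Define the *average* $\bar v\in L^1$ by
$$Q\int\zeta\bar v\,dy=\int\zeta(y)\,vJ\,d\mu,\qquad J=\langle dy,\vec T\rangle.$$

**Lemma 3.** *For a $(\delta,h)$-pair and $R'<R''<R$:*

**(a)** *$\int_{\mathbf B_{R''}}t^2\le Ch^2$ and $\int_{\mathbf B_{R'}}t^4\le C\delta^\gamma\int_{\mathbf B_{R''}}t^2$.*

**(b)** *If $M$ is minimal, then $\sup_{\operatorname{spt}T\cap\mathbf B_{R'}}|z|^2\le C\int_{\mathbf B_{R''}}|z|^2$.*

**(c)** *If $M$ is minimal, there is a solution $\phi$ on $B_{R'}$ with $\|\phi-\psi\|_{C^6}\le Ch$ and $\|\phi-\bar v\|_{L^1}\le Ch^2$.*

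*Proof.* By (7), $\operatorname{div}_Tz\ge\frac12\operatorname{tr}W-|\mathbf H||z|-C|z|^2$. Testing with $\zeta^2z$, for a cutoff $\zeta$, gives $\int\operatorname{tr}W\le Ch^2$ locally. If $\mathbf H=0$, then $\Delta_T|z|^2\ge-C|z|^2$, and the mean value inequality gives (b). Both estimates also appear in [BDF, Section 2].

For (a), fix a small constant $\delta_1$ and take $\delta$ much smaller. At almost every interior $X$ with $t^2>\delta_1$, there is a small stopping radius $s$ such that
$$[t^2]_s\ge\delta_1\ge\max\{[t^2]_{2s},[t^2]_{5s}\}.$$
Lemma 1 gives $[t^4]_s\le C\delta_1^\gamma[t^2]_s$. Since $t^2\le\operatorname{tr}W+Ct^4$, it follows that $\int_{\mathbf B_{5s}(X)}t^2\le C\int_{\mathbf B_s(X)}\operatorname{tr}W$. On $\{t^2\le\delta_1\}$ we have $t^2\le2\operatorname{tr}W$. Vitali's lemma proves the first estimate in (a). Lemma 1 and a finite covering prove the second.

For (c), let $\mathcal A$ be the nonparametric area integrand. Put $L\zeta=\operatorname{div}(D^2\mathcal A(D\psi)D\zeta)$. Let $\mathbf J^a_i$ be the component of $\vec T$ obtained from $J$ by replacing $dy_i$ with $dv^a$.

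On the graph of a linear map $\Lambda$, we have $\mathbf J=J\Lambda$ and $\operatorname{div}_T(0,\zeta(y))=J\,D\mathcal A(\Lambda):D\zeta$. Taylor expansion on the compact oriented Grassmannian therefore gives, for every tangent plane,
$$\operatorname{div}_T(0,\zeta)=\big(JD\mathcal A(D\psi)+D^2\mathcal A(D\psi)(\mathbf J-JD\psi)\big):D\zeta+O\big((t^2+|z|^2)|D\zeta|\big).$$
Integrate against $\mu$. The left side vanishes by stationarity. The first term on the right vanishes because $\psi$ is a solution. Since $\partial T=0$, the projection of $(\mathbf J-JD\psi)\mu$ is $QD(\bar v-\psi)$. Hence $L(\bar v-\psi)=\operatorname{div}F$ for a measure $F$ of mass at most $Ch^2$.

The operator $L$ is a small smooth perturbation of the Laplacian. Its Dirichlet solution operator on a ball maps $L^{2m}$ into $C^1$. By duality, there is $g$ with $Lg=\operatorname{div}F$ and $\|g\|_{L^1}\le Ch^2$. Then $\chi=\bar v-\psi-g$ solves $L\chi=0$ and has $L^1$ norm at most $Ch$. Thus $\|\chi\|_{C^3}\le Ch$ in the interior, and the graph of $\psi+\chi$ has $\|\mathbf H\|_{C^1}\le Ch^2$. Apply (E2) and then (E1). ∎

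In particular, for a pair,
$$\int(e+t^4+\kappa|z|t)\le C\delta^\gamma h^2\qquad\text{locally}.\tag{9}$$

### 4.3 Limits

Take $(\delta_k,h_k)$-pairs with $\delta_k\to0$. The projections to $\mathbb R^m$ of the measures $h_k^{-2}(|z|^2,U^{\mathsf T}z,W)\mu$ subconverge to measures $(w,b,\mathsf W)$. By (4)–(6) and (9),
$$\nabla w=2b,\quad\operatorname{div}b=\operatorname{tr}\mathsf W,\quad\nabla\operatorname{tr}\mathsf W=2\operatorname{div}\mathsf W,\quad
\begin{pmatrix}w&b^{\mathsf T}\\ b&\mathsf W\end{pmatrix}\ge0.\tag{10}$$
For any such triple, define $H_y=\int q^2\,dw$, $\mathcal D_y=\frac16\int q^3\,d\operatorname{tr}\mathsf W$, and $N_y=\mathcal D_y/H_y$. The computation of (8) applies with $\mathcal E=\kappa=0$.

**Lemma 4.** *Suppose (10) holds in a ball and $w\ne0$. Then $w$ has full support. For each $\nu>1$, the set $\{y:N_y(0+)\ge\nu\}$ has dimension at most $m-2$.*

*Proof.* Where $H_y>0$, the function $N_y$ is nondecreasing and $rH_y'/H_y=m+4+2N_y$. Thus positivity of $H_y$ at one radius implies positivity at all smaller radii. Connectedness gives full support.

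The same formulas show that normalized dilations about $y$ subconverge to a nonzero solution of (10) on $\mathbb R^m$ with constant frequency $N=N_y(0+)$ about the origin. For this limit, $G-2NI+N^2H=0$. Hence the matrix measure in (10) annihilates the vector field $(-N,y)$. In particular, $y\cdot\nabla w=2Nw$.

Suppose the set in the statement has positive $\mathcal H^d$ measure for some $d>m-2$. We use Federer's reduction. By monotonicity, $N_y(0+)$ is upper semicontinuous under convergence of triples and centers. So (F3) gives a homogeneous blow-up whose corresponding set still has positive $\mathcal H^d$ measure.

While the invariance space of $w$ has dimension at most $m-2$, blow up again at a point given by (F3) outside that space. Each step adds an invariant direction. We obtain a nonzero $w$, homogeneous of degree $2N\ge2\nu$, that depends only on $y_m$.

Frequency is determined by $w$, so it is constant about each $y_0\in\{y_m=0\}$. The matrix measure therefore annihilates both $(-N,y)$ and $(-N,y-y_0)$. Thus $\mathsf Wy_0=0$, and only $\mathsf W_{mm}$ can be nonzero. By (10), $\mathsf W_{mm}$ is constant and $w''=2\mathsf W_{mm}$. So $w$ is a polynomial of degree at most two, contradicting $2N>2$. ∎

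## 5. Distance from minimal graphs

Let $T$ be as in Theorem B; we may assume $\alpha\le1$. Fix a small dimensional constant $\varepsilon_0$. Let $\mathcal G$ consist of the minimal graphs with $C^2$ norm at most $\varepsilon_0$ over the ball of radius $2$ in any linear $m$-plane. For $x\in\operatorname{spt}T$, define
$$h(x,r)^2=\min_{M\in\mathcal G}\int(1-|X|^2)_+^2\operatorname{dist}(X,M)^2\,d\|T_{x,r}\|.$$
Put $r_j=8^{-j}$ and
$$h_j=h(x,r_j),\qquad a_j=\log_8\frac{h_j}{h_{j+1}},\qquad
\delta_j=r_j^\alpha+\min_\pi\sup_{\operatorname{spt}T_{x,r_j}\cap\mathbf B_1}\operatorname{dist}(\cdot,\pi),$$
where $\pi$ ranges over linear $m$-planes. Clearly $h_j\le C\delta_j$. If some $h_j=0$, the constancy theorem makes $x$ regular. So assume $h_j>0$.

Tangent cones are dilation invariant, and a cone with $h=0$ is flat. This gives the following alternative.

**(C)** Suppose $T_{x,r_j}$ converges along a subsequence. If the limit is flat, then $\delta_{j+i}\to0$ for each fixed $i\in\mathbb Z$. Otherwise $h_{j+i}$ has a positive limit independent of $i$, so $a_{j+i}\to0$.

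**Lemma 5.** *Suppose $\delta_j$ is small, and rotate an optimal plane to $\mathbb R^m$. There is a minimal graph $M_j$, of a function $\psi_j$, such that $(T_{x,r_j},M_j)$ is a $(C\delta_j,Ch_j)$-pair in $\mathbf B_{1/2}$ and $\|\psi_j-\bar v\|_{L^1}\le Ch_j^2$.*

*Moreover, fix $s\le1/8$. If $\delta_j$ is small in terms of $s$, then for $X\in\operatorname{spt}T_{x,r_j}\cap\mathbf B_{1/8}$,*
$$\big|h(x+r_jX,sr_j)^2-s^{-m-6}H_{p(X)}(s)\big|\le C_s\delta_j^\gamma h_j^2.\tag{11}$$

*Proof.* We begin with an observation. Suppose a $\delta$-admissible current lies within $\delta$ of $\mathbb R^m$ in $\mathbf B_1$, and let $M'\in\mathcal G$ be optimal for it. The support projects onto $B_{1-\delta}$. The lower mass bound then shows that every point of $B_1$ is within $C\delta^{2/(m+4)}$ of $M'$.

Hence $M'$ is a graph over $B_{3/2}$ of some $\psi'$ with bounded $C^2$ norm. Interpolation gives $|\psi'|+|D\psi'|\le C\delta^\gamma$ on $B_1$. On the support, therefore,
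$$\operatorname{dist}((y,v),M')\ge(1-C\delta^\gamma)|v-\psi'(y)|.\tag{12}$$

Apply this to $T_{x,r_j}$. Locally $\|\psi'\|_{L^2}\le C\delta_j$, so (E1) gives $\|\psi'\|_{C^5}\le C\delta_j$. Lemma 3(b) gives $|v-\psi'|\le Ch_j$ in the interior. Lemma 3(c) now provides $\psi_j$.

Let $\zeta=(1-|\cdot-X|^2/s^2)_+^2$. Up to $C_s\delta_jh_j^2$, the quantities $s^{-4}H_{p(X)}(s)$, $\int\zeta|z|^2$ and $\int\zeta|v-\psi_j|^2$ agree. The upper bound for $h$ in (11) follows by using a rescaled piece of $M_j$ as a competitor.

For the lower bound, apply (12) at center $X$ and scale $s$. Let $\psi'$ now denote the optimal graph there, scaled back. Let $g$ be the projection of $\psi'-\psi_j$ onto the closed ball of radius $Ch_j\ge\sup|v-\psi_j|$. Then
$$|v-\psi'|^2\ge|v-\psi_j-g|^2\ge|v-\psi_j|^2-2g\cdot(v-\psi_j).$$
In $\int\zeta g\cdot(v-\psi_j)\,d\mu$, replace $\zeta$ by the corresponding weight $\zeta_0(y)$ on $\mathbb R^m$, and replace $\mu$ by $J\mu$. This costs $C_s\delta_jh_j^2$. The resulting integral is $Q\int\zeta_0g\cdot(\bar v-\psi_j)\,dy=O(h_j^3)$. ∎

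Comparing $M_j$ with its tangent plane gives $\delta_{j+k}\le C8^{-k\alpha}\delta_j+C8^kh_j$ when $\delta_j$ is small. When it is not small, $h_j$ is bounded below by (C). Thus, for a fixed integer $k_0$ and all large $j$,
$$\delta_{j+k_0}\le\tfrac14\delta_j+Ch_j,\qquad\delta_{j+1}\le8\delta_j.\tag{13}$$

**Lemma 6.** *If $a_j\le\Lambda$ and $\delta_j$ is small in terms of $\Lambda$, then*
$$a_{j+1}\le C_\Lambda,\qquad a_{j+2}\le a_{j+1}+C_\Lambda\delta_j^\gamma.$$

*Proof.* Use $M_j$ with center $p(0)$. By Lemma 3, (9) and (11), we have $\mathcal E\le C\delta_j^\gamma h_j^2$, $H(1/8)\ge c_\Lambda h_j^2$, and $N(1/8)\le C_\Lambda$.

Consider an interval $[s,1/8]\subset[8^{-3},1/8]$ on which $H\ge\delta_j^{\gamma/2}h_j^2$. There (8) gives $N\le C_\Lambda$, and then the better bound $H\ge c'_\Lambda h_j^2$. By continuity, these bounds hold on all of $[8^{-3},1/8]$. Consequently $N'\ge-C_\Lambda\delta_j^\gamma$ on that interval.

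For $i=1,2$, formulas (8) and (11) show that $a_{j+i}+1$ is the logarithmic average of $N$ over $[8^{-i-1},8^{-i}]$, up to $C_\Lambda\delta_j^\gamma$. Both claims follow. ∎

## 6. Infinite-order decay implies regularity

**Proposition 7.** *If $h_j=O(r_j^k)$ for every $k$, then $x$ is regular.*

*Proof.* Take $x=0$. By (13), $\delta_j$ decays geometrically. Consecutive optimal planes differ by at most $C\delta_j$, so they converge, say to $\mathbb R^m$. Restrict $T$ to a small product neighborhood of $0$. For each small $r$, Lemma 5 gives a solution $\psi_r$ on $B_r$ such that
$$\sup\big(|D\psi_r|+r|D^2\psi_r|\big)\to0,\qquad|v-\psi_r|\le C_kr^k\text{ on }\operatorname{spt}T\cap\mathbf C_r.\tag{14}$$
Constants below may depend on $T$.

**Step 1: stopping scales.** Fix a small $s_0$. Call $B_s(y)$, with $|y|,s\le s_0$, *good* if it carries a solution $\psi_{y,s}$ with
$$|D\psi_{y,s}|+s|D^2\psi_{y,s}|\le1$$
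and $|v-\psi_{y,s}|\le s^7$ on the support above it. Otherwise call it *bad*.

By (14), a bad ball satisfies $s^7\le C_k(|y|+s)^k$ for all $k$. For small $s_0$, this implies $s\le C_k|y|^k$ for all $k$, with new constants. Define
$$\ell(y)=\sup\{(s-|y-y'|)_+:B_s(y')\text{ is bad}\},$$
with $\sup\emptyset=0$. The function $\ell$ is $1$-Lipschitz and vanishes to infinite order at $0$. The ball $B_s(y)$ is good whenever $\ell(y)<s\le s_0$.

The support projects onto the base. Hence, by (E1), two solutions $\psi_{y,s}$ at comparable scales have $i$-th derivatives differing by at most $Cs^{7-i}$ on $B_{s/2}(y)$, for $i\le6$. Sum dyadically up to $s_0$ and compare there with $\psi_{2s_0}$. On their half-balls, these solutions have uniformly bounded $C^6$ norms. Their slopes are as small as desired if $s_0$ is small.

Apply Lemma 3(c) after rescaling by $s$, with $h=Cs^6$. For $y$ near $0$ and small $s>\ell(y)$, it gives solutions $\phi_{y,s}$ on $B_{s/4}(y)$ with
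$$\|\phi_{y,s}\|_{C^6}\le C,\qquad|v-\phi_{y,s}|\le Cs^7,\qquad\|\phi_{y,s}-\bar v\|_{L^1}\le Cs^{m+13}.\tag{15}$$

**Step 2: the reference surface.** For small $\tau>0$, put $\ell_\tau=\max(\ell,\tau)$. On a fixed neighborhood of $0$, take a Whitney partition of unity $\theta_i$ with bounded overlap. We require $\operatorname{spt}\theta_i\subset B_{\ell_i/10}(y_i)$ and $|D^k\theta_i|\le C\ell_i^{-k}$, where $\ell_i=\ell_\tau(y_i)$. Set
$$\varphi_\tau=\sum_i\theta_i\phi_{y_i,4\ell_i}.$$

All these solutions approximate the same function $\bar v$. So (15) and (E1) show that the $k$-th derivatives of neighboring solutions differ by at most $C\ell_i^{13-k}$. Thus $\varphi_\tau$ is uniformly bounded in $C^6$, and its graph satisfies $|\mathbf H|+|\nabla\mathbf H|\le C\ell_\tau^{10}$.

Let $\tau\to0$ along a subsequence. We obtain a $C^5$ graph $M$ through $0$, with small slope. Writing $\ell(X)=\ell(y)$, we have on $\operatorname{spt}T$ near $0$
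$$|z|\le C\ell^7,\qquad|\mathbf H|+|\nabla\mathbf H|\le C\ell^{10}.\tag{16}$$
Also $p_\#T=Q[\![M]\!]$ near $0$, with $Q\ge1$. By (16), a point of $M\cap\{\ell=0\}$ is the only support point in its $p$-fiber. Hence $T=Q[\![M]\!]$ on $\{\ell=0\}$, and $e=t=0$ almost everywhere there.

**Step 3: estimates at a stopping scale.** For $X=(y,v)\in\operatorname{spt}T$ with $\ell(X)>0$, choose a bad ball $B_s(y')$ with $s-|y-y'|\ge\ell(y)/2$. Write $s=s(X)$. Then $s=O(|X|^2)$, and $\ell\le Cs$ on $\mathbf B_{100s}(X)$.

After rescaling by $s$ about $X$ and rotating, $(T,M)$ is a $(Cs^\alpha,Cs^6)$-pair in $\mathbf B_{50}$. Lemma 3 and (16) give, for balls centered at $X$,
$$\int_{\mathbf B_{10s}}t^2\le Cs^{m+12},\qquad\int_{\mathbf B_{5s}}e\le Cs^{m+14},\qquad\int_{\mathbf B_{5s}}t^4\le Cs^{\alpha\gamma}\int_{\mathbf B_{10s}}t^2.\tag{17}$$

We claim that, for $X$ near $0$,
$$\int_{\mathbf B_{s/10}(X')}|z|^2\ge cs^{m+14}\qquad\text{for all }X'\in\operatorname{spt}T\cap\mathbf B_s(X).\tag{18}$$
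Otherwise a sequence of these pairs, with $X\to0$, has a limit $w$ vanishing on an open set. By Lemma 4, $w=0$. Along that sequence, $\int_{\mathbf B_{40s}(X)}|z|^2=o(s^{m+14})$.

By (16) and (E2), there is a minimal graph over $B_{10s}(y)$ within $Cs^{12}$ of $M$, with small rescaled $C^2$ norm. By Lemma 3(b), the support lies within $o(s^7)$ of this graph over $B_{2s}(y)\supset B_s(y')$. Then $B_s(y')$ is good, a contradiction. This proves (18).

**Step 4: summing the errors.** Use the quantities of Section 4.1 with $o=0$. If $H(r)=0$ for some small $r$, then $T=Q[\![M]\!]$ near $0$, and we are done. Assume $H>0$.

Fix a small $r$. Choose disjoint balls $\mathbf B_{s_i}(X_i)$, with $s_i=s(X_i)$ and $\rho(X_i)<r$, whose fivefold enlargements cover $\operatorname{spt}T\cap\{\rho<r,\ \ell>0\}$. Put $q_i=q(X_i)+rs_i$. On $\mathbf B_{10s_i}(X_i)$,
$$q\le Cq_i,\qquad q_i^3\le Cq^3+Cr^2s_i^2q_i.\tag{19}$$

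Move a distance $s_i/2$ from $p(X_i)$ along the geodesic toward $0$. Let $X_i'$ be a support point in the $p$-fiber of the resulting point. Then $\mathbf B_{s_i/10}(X_i')\subset\mathbf B_{s_i}(X_i)$, and $q\ge cq_i$ on this smaller ball. So (18) gives
$$\sum_is_i^{m+14}q_i^2\le CH,\qquad r^2\sum_is_i^{m+14}q_i\le CrH'.\tag{20}$$

In particular $s_i^{m+18}\le CH$. Hence $s_i^{\alpha\gamma}\le CH^\beta$, where $\beta=\alpha\gamma/(m+18)$. The enlarged balls of any one dyadic size have bounded overlap. Summing over sizes gives
$$\sum_is_i^{\alpha\gamma}1_{\mathbf B_{10s_i}(X_i)}\le CH^\beta.$$
Combining this with (17), (19) and (20), we find
$$\int(rq^2+r^2q|z|)e\le CrH,\qquad\int q^3t^4\le CH^\beta(\mathcal D+rH').$$
Therefore
$$\mathcal E/H\le Cr+CH^\beta(N+rH'/H).$$

For small $r$, the second formula in (8) now gives $N\le CrH'/H\le C'(1+N)$. The first gives
$$(\log(1+N))'\ge-C-CH^{\beta-1}H'.$$
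The right side is integrable down to $0$. Hence $N$ is bounded, and $H(r)\ge cr^C$. But (16) shows that $H$ vanishes to infinite order. This contradiction proves the proposition. ∎

## 7. Proof of the regularity theorems

**Lemma 8.** *At each singular point $x$, the sequence $a_j$ converges to a finite limit $a(x)\ge0$.*

*Proof.* Fix $\Lambda$ and an interval $[b,c]$ with $b<c$ and $0\notin[b,c]$. We claim that there are no arbitrarily late indices $j<k$ with
$$a_{j-1}\le\Lambda,\qquad a_j\le b,\qquad a_k\ge c,\qquad b<a_i<c\quad(j<i<k).$$

Suppose there were. Lemma 6 and (C) give $a_{j+1}\le a_j+o(1)$, so $k>j+1$. The intermediate $a_i$ stay away from zero. Thus (C) gives $\max_{j-1\le i\le k}\delta_i\to0$.

For $j<i\le k$, the numbers $h_i$ increase or decrease geometrically. Hence $\sum_{i=j-1}^kh_i^\gamma\to0$. By (13),
$$\sum_{i=j-1}^k\delta_i^\gamma\le C\delta_{j-1}^\gamma+C\sum_{i=j-1}^kh_i^\gamma\to0.$$
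Summing Lemma 6 gives $a_k\le a_j+o(1)$, a contradiction. This proves the claim.

Proposition 7 implies $\liminf a_j<\infty$. By Lemma 6 and (C), there is $L\ge1$ such that infinitely many pairs of consecutive terms are at most $L$. The claim for $[L,L+1]$ shows that $a_j$ is bounded above. The claim for all other intervals then gives $\liminf a_j=\limsup a_j$. The limit is nonnegative because $h_j$ is bounded. ∎

**Proof of Theorem B.** Suppose $\mathcal H^d(\operatorname{Sing}T)>0$ for some $d>m-2$. By (F1) and (F2), the density is an integer at $\mathcal H^d$-almost every point.

Lemma 8 and a countable decomposition give a set $F$ of singular points with $\mathcal H^d(F)>0$ and a common density. They also give $j_0$ and $\nu$ such that
$$a_j(x')\ge\nu\qquad(x'\in F,\ j\ge j_0),$$
and one of the following holds:

- **Case I:** $\nu>0$.
- **Case II:** $\nu=-1/2$, and $a(x')=0$ throughout $F$.

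By (F3), there are $x\in F$ and a subsequence along which the closures of $r_j^{-1}(F-x)\cap\mathbf B_{1/20}$ converge to a compact set $F_\infty$ with $\mathcal H^d(F_\infty)>0$. We may assume that $T_{x,r_j}$ converges to a cone. By upper semicontinuity of density, $F_\infty$ lies in its spine. The cone is therefore flat, and $\delta_j\to0$ along the subsequence.

Let $(w,b,\mathsf W)$ be a limit of the pairs from Lemma 5, normalized by $h_j$. Since $a_j(x)$ is bounded, (11) shows that $w\ne0$.

Let $y\in F_\infty$, and choose $x_j\in F$ with $(x_j-x)/r_j\to y$. For $i\ge1$,
$$h(x_j,r_{j+i})\le8^{-(i-1)\nu}h(x_j,r_{j+1})\le C8^{-i\nu}h_j.$$
Passing to the limit in (11) gives $H_y(s)\le Cs^{m+6+2\nu}$ for $s=8^{-i}$. Thus
$$N_y(0+)\ge1+\nu\qquad(y\in F_\infty).\tag{21}$$
In Case I, this contradicts Lemma 4.

In Case II, $h_{j+1}/h_j\to1$ along the full sequence. Hence $r_j^\alpha=o(h_j)$, and (13) gives $\delta_j\le Ch_j$. By Lemmas 3 and 5, the hypotheses of Lemma 2 hold after dilation by $16$. We obtain a Dir-minimizer $u$ on $B_{1/16}$.

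The functions $\psi_j/h_j$ are bounded in $C^5$, and $\|\psi_j-\bar v\|_{L^1}\le Ch_j^2$. They therefore converge to the average $\bar u$ of $u$. It follows that
$$w=\sum_i|u_i-\bar u|^2\,dy\qquad\text{on }B_{1/16}.$$
This density is continuous, and it is not identically zero by Lemma 4. At a point where it is positive, $N_y(0+)=0$. So (21) forces all values of $u$ to coincide on $F_\infty$, contradicting (Q2). ∎

**Proof of Theorem A(1).** Cone comparison shows that $r^{-m}\mu(\mathbf B_r(x))+Cr^2$ is nondecreasing for small $r$. Hence $cr^m\le\mu(\mathbf B_r(x))\le Cr^m$, locally uniformly on the support.

Let $V$ be a compactly supported $C^1$ vector field. A partition of unity at scale $r$ writes $V=\sum V_i$ near the support. There are at most $Cr^{-m}$ terms, each supported in a ball of radius $r$, with $|DV_i|\le C/r$.

For small $|\tau|$, compare $T$ with its image under $\mathrm{id}+\tau rV_i$. Inequality (1) gives
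$$-\omega(r)r^m\le\tau r\int\operatorname{div}_TV_i+C\tau^2r^m.$$
We may assume $\omega>0$. Taking $\tau=\pm\sqrt{\omega(r)}$ and summing,
$$\Big|\int\operatorname{div}_TV\Big|\le C\frac{\sqrt{\omega(r)}}r\longrightarrow0.$$
So $T$ is stationary, and Theorem B applies.

If $n=1$, then locally $T$ is a sum of boundaries of nested sets, with additive masses [Si, §27]. Each boundary inherits (1) and is therefore stationary. The lower mass bound makes the sum locally finite. By [Ta], each boundary is regular outside a closed set of dimension at most $m-7$. Regular boundaries that meet coincide locally, by nestedness and the strong maximum principle. This gives the bound $m-7$. ∎

## 8. Examples at the threshold

If $\Omega$ is a smooth closed $m$-form with Euclidean norm at most $1$ on a ball $\mathbf B$, then every competitor there satisfies
$$\|T\|(\mathbf B)-\|T+\partial S\|(\mathbf B)\le\int_{\mathbf B}(1-\langle\Omega,\vec T\rangle).\tag{22}$$
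To reach the endpoint, we calibrate several differently tilted planes at once.

**Lemma 9.** *Let $P_i$ be finitely many graphs $v=v_i+L_iy$, with $|L_i|\le\theta$ and $|v_i-v_j|\ge a$ for $i\ne j$. Suppose $\theta$ and $\theta r/a$ are below a dimensional constant. Then there is a smooth closed form $\Omega$ on $\mathbf C_r$, with $|\Omega|\le1$, that equals the unit volume form $\Omega_i$ of $P_i$ on $\{|v-v_i|<a/100\}$.*

*Proof.* Write $\Omega_i=J_i\,dy+\sum_kdv^k\wedge\sigma_{ik}$, where $|J_i-1|\le C\theta^2$ and the constant forms $\sigma_{ik}$ have norm at most $C\theta$. A primitive of $\Omega_i-dy$ is
$$\nu_i=(J_i-1)y_1\,dy_2\wedge\dots\wedge dy_m+\sum_k(v-v_i)^k\sigma_{ik}.$$
Choose cutoffs $\chi_i(v)$ equal to $1$ for $|v-v_i|\le a/4$, supported in $|v-v_i|<a/2$, with $|D\chi_i|\le C/a$. Put
$$\Omega'=dy+\sum_id(\chi_i\nu_i).$$
Its $dy$ coefficient is $1+O(\theta^2)$, and its other coefficients are $O(\theta)$. Hence $|\Omega'|\le1+\kappa_0$, with $\kappa_0=C\theta^2$.

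Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1/16]$ and to $1$ on $[1/8,\infty)$. Put $\kappa_i=\kappa_0\zeta(\operatorname{dist}(\cdot,P_i)/a)^2$. Let $\lambda_i=x_1\,dx_2\wedge\dots\wedge dx_m$, in oriented orthonormal coordinates along $P_i$ centered at $(0,v_i)$. Define
$$\Omega=(1-\kappa_0)\Omega'+\sum_id\big((\kappa_0-\kappa_i)\lambda_i\big).$$

Outside the $a/8$-neighborhoods of the planes, $|\Omega|\le(1-\kappa_0)(1+\kappa_0)\le1$. In the $i$-th neighborhood,
$$\Omega=(1-\kappa_i)\Omega_i-d\kappa_i\wedge\lambda_i.$$
These two terms are orthogonal. There $|\lambda_i|\le C(r+\theta a)$, so
$$|d\kappa_i\wedge\lambda_i|^2\le C\kappa_i\kappa_0(r/a+\theta)^2\le\kappa_i.$$
Thus $|\Omega|^2\le(1-\kappa_i)^2+\kappa_i\le1$. Finally, $\kappa_i=0$ where $|v-v_i|<a/100$. ∎

**Lemma 10.** *Let $u$ be a Lipschitz $Q$-valued map on $\mathbb R^m$, and let $\sigma\ge0$ be bounded and Lipschitz, with $|u_i|\le C\sigma^2$. Suppose that on $\{\sigma>0\}$, the map $u$ locally splits into smooth sheets satisfying*
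$$|u_i-u_j|\ge c\sigma^2\quad(i\ne j),\qquad|Du_i|\le C\sigma,\qquad|D^2u_i|\le C.$$
*For small $\eta>0$, the graph of $\eta u$ has gauge $C\eta^2r^2$, with $R_0=\infty$.*

*Proof.* Consider a ball of radius $r$ centered above $y_0$. Put $\sigma_0=\sigma(y_0)$, and fix a large constant $\Lambda$.

If $\sigma_0\le\Lambda r$, then $|Du|\le C_\Lambda r$ almost everywhere on $B_r(y_0)$. Use $\Omega=dy$ in (22).

If $\sigma_0>\Lambda r$, then $u$ splits into smooth sheets on $B_r(y_0)$. Apply Lemma 9 to the tangent planes of $\eta u$ above $y_0$, with $a=c\eta\sigma_0^2$ and $\theta=C\eta\sigma_0$. Since $\theta r/a\le C/\Lambda$, the lemma applies, and each sheet stays in the region where $\Omega=\Omega_i$. Along that sheet, the tangent plane varies by at most $C\eta r$. The integrand in (22) is therefore at most $C\eta^2r^2$. ∎

**Proof of Theorem A(2).** Choose a smooth real function $\Phi$ with bounded $C^2$ norm and zero set $K$. A rapidly convergent sum of nonnegative bump functions provides one. Fix a unit vector $\mathbf e\in\mathbb R^n$. Apply Lemma 10 to
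$$u_i=i\Phi^2\mathbf e\quad(1\le i\le Q),\qquad\sigma=|\Phi|,$$
with $C\eta^2\le\varepsilon$.

Off $K$, the sheets are smooth and disjoint. At a point of $K$, the bound $|u_i|\le C\sigma^2$ makes the tangent cone $Q[\![\mathbb R^m]\!]$. If that point were regular, the support would locally be a single-valued graph. This is impossible, since the complement of $K$ is dense and carries $Q$ distinct sheets. ∎

**Proof of Theorem A(3).** Choose a discrete subset $\{y_l\}$ of $\mathbb R^m\setminus K$, closed in that open set and accumulating at every point of $K$. Choose a smooth $\Psi:\mathbb R^m\setminus K\to\mathbb C$ whose image contains the unit disc on each of a family of small disjoint balls about the $y_l$. Take the radii to be less than $\frac12\operatorname{dist}(y_l,K)$.

By Sard's theorem, $\Psi$ has a regular value $c$ in the unit disc. Then $\Sigma=\Psi^{-1}(c)$ is a smooth $(m-2)$-manifold with $K\subset\overline\Sigma$.

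Choose a smooth $f>0$ on $\mathbb R^m\setminus K$, again a rapidly convergent sum of bumps, so that $\Phi=f(\Psi-c)$ extends smoothly by zero with bounded $C^2$ norm. Regard $\mathbb C$ as a subspace of $\mathbb R^n$, and set
$$u=\sum_{\zeta^Q=\Phi^{2Q+1}}[\![\zeta]\!],\qquad\sigma=|\Phi|^{1+1/(2Q)}.$$
The local sheets are the branches of $\Phi^{2+1/Q}$, so Lemma 10 applies. As before, the singular set is $\{\Phi=0\}=K\cup\Sigma$, with tangent cone $Q[\![\mathbb R^m]\!]$ at each of its points.

Near $\Sigma$, the real and imaginary parts of $\Phi$ are two coordinates of a chart. There the current is diffeomorphic to $\{\zeta^Q=\xi^{2Q+1}\}\times\mathbb R^{m-2}$, which is genuinely branched of order $Q$. ∎

**A non-minimizing current covered by Theorem A(1).** Near $0\in\mathbb C^2$, let $T$ be the sum of the graphs of $\zeta^3$ and $2\bar\zeta^3$. Each graph is minimizing, so a ball meeting only one has no deficit.

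Suppose a ball of radius $r$, centered above $\zeta_0$, meets both. If $|\zeta_0|\le\Lambda r$, the form $dy$ bounds the deficit by $Cr^6$. Otherwise $|\zeta_0|^3\le Cr$, and Lemma 9 with $a\sim|\zeta_0|^3$ and $\theta\sim|\zeta_0|^2$ bounds it by $C|\zeta_0|^2r^4$. Thus $T$ has gauge $Cr^{8/3}$.

If $T$ were minimizing near $0$, Lemma 2 and subtraction of the harmonic average would make $\pm L(\zeta^3)$ Dir-minimizing, where $L=\operatorname{diag}(-1,3)$. On the unit disc, consider $\pm L\sqrt{\xi^2-\tau\chi(\xi)}$, where $\chi$ is a cutoff equal to $1$ on $B_{1/2}$.

Inside $B_{1/2}$, the energy per sheet is ten times the area of the image of the square root, which changes by $O(\tau^2)$. Outside, integration by parts gives the derivative at $\tau=0$:
$$\int_0^{2\pi}L(e^{i\vartheta})\cdot L(e^{-i\vartheta})\,d\vartheta=-8\pi.$$
So the energy decreases for small $\tau>0$. Pulling back by $\xi=\zeta^3$ contradicts Dir-minimality. Hence Theorem A(1) covers currents that Almgren's theorem does not.
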